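\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Bld}{\mathcal{B}}
\newcommand{\Cpt}{\mathfrak{K}}
\newcommand{\Adj}{\mathfrak{L}}
\newcommand{\Mult}{\mathfrak{M}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}

\swapnumbers
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\title[Kasparov's Representation Ring for SL(3)]{Kasparov's Representation Ring for SL(3) over a Non-Archimedean Local Field}
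\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine Kasparov's representation ring $R(G)$ for the property (T) group $G=\mathrm{SL}(3,k)$, where $k$ is any non-archimedean local field. It is the product of $\Z$ with the equivariant $K$-theory of the Bruhat-Tits building. More generally, on $C^*$-algebras with trivial action, the complement of the gamma element in $G$-equivariant $KK$-theory is ordinary $KK$-theory. Earlier computations, beginning with Kasparov's for the Lorentz groups, concern groups whose gamma element is $1$. Our proof uses a symbol calculus built from characters of congruence subgroups, and a lifting theorem for the resulting extension of $C^*$-algebras.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a second countable locally compact group. A \emph{Fredholm representation} of $G$ is a pair of unitary representations, together with a Fredholm operator that intertwines them up to compact operators. The homotopy classes of these form \emph{Kasparov's representation ring} $R(G)=KK^G(\C,\C)$, which is the ring of scalars for equivariant $KK$-theory. If $G$ is connected, or reductive over a local field, then $R(G)$ contains a distinguished idempotent $\gamma$, and $\gamma R(G)$ can be calculated from the compact subgroups of $G$ \cite{Kas88,KS91}. So the whole ring is known when $\gamma=1$. This identity was proved by Kasparov for the Lorentz groups \cite{Kas84}, by Julg and Valette for $\mathrm{SL}(2,\mathbb{Q}_p)$ \cite{JV84}, by Julg and Kasparov for $\mathrm{SU}(n,1)$ \cite{JK95}, and by Higson and Kasparov for all a-T-menable groups \cite{HK01}.

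The identity fails for noncompact groups with property (T), and we have found no such group in the literature for which $(1-\gamma)R(G)$ has been determined. The closest results are these. For reductive groups, Lafforgue proved that $1-\gamma$ acts as zero on the $K$-theory of the reduced $C^*$-algebra \cite{Laf02}. Puschnigg classified the finitely summable Fredholm representations of higher rank groups \cite{Pus11}. Pierrot \cite{Pie01} and Prudhon \cite{Pru05} studied the $K$-theory of the full $C^*$-algebras of certain Lie groups with property (T). For a discrete group, $R(G)$ is the $K$-homology of the full $C^*$-algebra, but for other groups this is false in general.

Our aim is to compute $R(G)$ when $G=\mathrm{SL}(3,k)$ and $k$ is a non-archimedean local field of any characteristic. We shall prove that there is a ring isomorphism
\[
R(G)\stackrel{\cong}{\longrightarrow} \Z\times RK^0_G(\Bld),
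\]
where $\Bld$ is the Bruhat-Tits building, and where the integer attached to a Fredholm representation is its index on $G$-fixed vectors. Thus the isolation of the trivial representation accounts for all of $(1-\gamma)R(G)$. In fact we shall show that
\[
(1-\gamma)KK^G_*(A,B)\cong KK_*(A,B)
\]
for all separable $C^*$-algebras $A$ and $B$ with trivial action.

The proof runs as follows. Suppose that $x\in R(G)$ is annihilated by $\gamma$ and has index zero on fixed vectors. We first show, in Section~\ref{sec-full}, that $x$ determines the zero class in the $K$-homology of $C^*(G)$. Informally, $x$ is then carried by vectors of arbitrarily high frequency, meaning vectors that are fixed only by very small open subgroups.

On such vectors the deep congruence subgroups act through abelian quotients, whose characters are parametrized by large elements of the dual $\mathfrak{g}^*$ of the Lie algebra. After rescaling, only the directions of these elements remain. In this way we obtain, in Section~\ref{sec-symbols}, a $*$-homomorphism
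\[
\Op\colon C\bigl(\PP(\mathfrak{g}^*)\bigr)\longrightarrow \Mult\bigl(C^*(G)\bigr)
\]
into the multiplier algebra that is equivariant modulo $C^*(G)$. Its values commute with every operator that commutes with a maximal compact subgroup. As a result $x$ extends to the middle term of an extension
\[
0\longrightarrow I\longrightarrow \Psi\longrightarrow \Sigma\longrightarrow 0 ,
\]
in which $I\subseteq C^*(G)$ is the kernel of the trivial representation and $\Sigma$ is a suitable algebra of functions on $\PP(\mathfrak{g}^*)$. The extended class vanishes on $I$, and $\gamma$ acts as the identity on $\Sigma$, so one expects that $x=0$.

The main difficulty is that $KK^G$ is not exact on arbitrary extensions, even of commutative algebras. One needs an equivariant completely positive section. In Section~\ref{sec-dilations} we give a local criterion for such a section to exist after stabilization, and in Section~\ref{sec-two} we verify it. The criterion holds wherever the action on $\PP(\mathfrak{g}^*)$ is amenable. At the remaining points, which come from matrices of rank one, we use the fact that every nontrivial irreducible unitary representation of $G$ is weakly contained in one that lives on the projective plane.

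The main theorems are assembled in Section~\ref{sec-main}. There we also express $R(G)$ and its odd counterpart in terms of the character rings of the parahoric subgroups, and show that the odd group has infinite rank. The argument is specific to $\mathrm{SL}(3)$, and we make no claim about $\mathrm{SL}(n)$ for $n\ge 4$.

\section{The gamma element}
\label{sec-gamma}

This section fixes notation and lists the results from $KK$-theory that we shall need.

\subsection{Conventions}

Let $k$ be a non-archimedean local field, with ring of integers $\OO$, uniformizer $\varpi$ and residue field of order $q$. Put $G=\mathrm{SL}(3,k)$ and $K=\mathrm{SL}(3,\OO)$, and for $n\ge 1$ let $K_n\subseteq K$ be the kernel of reduction modulo $\varpi^n$. Let $\PP=G/P$ be the space of lines in $k^3$. The parabolic subgroup $P$ maps onto $L=\mathrm{GL}(2,k)$, with abelian kernel.

A \emph{$G$-algebra} is a separable $C^*$-algebra with a continuous action, and a \emph{$G$-space} is second countable and locally compact. We write $\Cpt$ and $\Adj$ for the compact and the adjointable operators between Hilbert modules. For $KK^G$ we follow \cite{Kas88}. In particular, if $F$ is the operator in a cycle, then $g\mapsto g(F)$ is norm-continuous. The groups $KK_*^G(A,B)$ are $R(G)$-modules, and the Kasparov product is $R(G)$-bilinear. We put $R^i(G)=KK^G_i(\C,\C)$, and we denote full and reduced descent by $j^G$ and $j^G_r$.

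\subsection{The building}

\begin{theorem}[{\cite{KS91}; see also \cite[Secs.\,7, 8]{MN06}}]
\label{thm-gamma}
There is an idempotent $\gamma\in R(G)$ with the following properties.
\begin{enumerate}[\rm (i)]
\item It factors in $KK^G$ through a proper $G$-algebra.
\item It restricts to $1$ on every compact subgroup.
\item Pullback to the building identifies $\gamma R^*(G)$ with the representable $K$-theory ring $RK^*_G(\Bld)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Laf02}]
\label{thm-lafforgue}
The class $j^G_r(\gamma)$ acts as the identity on $K_*(C^*_r(G))$.
\end{theorem}

\subsection{Amenable actions}

Let $H$ be a second countable locally compact group. We use amenability in the following form \cite{AR00}.

\begin{definition}
\label{def-amenable}
An $H$-space $Y$ is \emph{amenable} if for all compact sets $Q\subseteq Y$ and $\Omega\subseteq H$, and all $\varepsilon>0$, there is $\zeta\in C_c(Y\times H)$ such that the functions $\zeta_y=\zeta(y,\cdot)$ lie in the unit ball of $L^2(H)$, and
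\[
\|\zeta_y\|^2>1-\varepsilon\quad\text{and}\quad \|g\cdot \zeta_{g^{-1}y}-\zeta_y\|<\varepsilon
\qquad \forall y\in Q,\ \forall g\in \Omega .
\]
Here $H$ acts on $L^2(H)$ by left translation.
\end{definition}

\begin{theorem}[{\cite[Ch.\,6]{BEW24}, \cite{BC22}}]
\label{thm-criterion}
An $H$-space whose orbits are locally closed and whose stabilizers are amenable is amenable.
\end{theorem}

The orbits of $G$ on the $k$-points of an algebraic $G$-variety are locally closed, in every characteristic \cite[6.15]{BZ76}. So an open or closed invariant subset of such a space is amenable as soon as its stabilizers are solvable.

\begin{theorem}[{\cite{Tu99}; see \cite[Sec.\,8]{MN06} for this formulation}]
\label{thm-tu}
Let $Y$ be an amenable $H$-space. If $\delta\in R(H)$ restricts to $1$ on every compact subgroup, then its pullback to $RK^0_H(Y)$ is invertible. In particular, if $\delta$ is also idempotent, then $\delta\cdot 1_D=1_D$ for every $H$-$C_0(Y)$-algebra $D$.
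\end{theorem}

The group $L$ is a-T-menable, since it acts properly on the product of a tree and a line. By \cite{HK01}, the unit of $R(L)$ factors through a proper $L$-algebra, and the map $C^*(L)\to C^*_r(L)$ is an isomorphism in $K$-theory.

\begin{lemma}
\label{lem-plane}
$\gamma\cdot 1_{C(\PP)}=1_{C(\PP)}$.
\end{lemma}

\begin{proof}
The unit of $R(L)$ factors through an $L$-$C_0(Y)$-algebra $D$, where $Y$ is a proper $L$-space. As a $P$-space, $Y$ has closed orbits and amenable stabilizers. Theorems~\ref{thm-criterion} and~\ref{thm-tu} give $\gamma|_P\cdot 1_D=1_D$. Since the unit of $R(P)$ factors through $D$, it follows that $\gamma|_P=1$. The class $\gamma\cdot 1_{C(\PP)}$ is induced from $\gamma|_P$ \cite[Sec.\,3]{Kas88}, and the lemma follows.
\end{proof}

\section{The full group C*-algebra}
\label{sec-full}

The algebras $C^*(G)$ and $C^*(L)$ are liminal \cite{Ber74}. So they and their ideals are nuclear and satisfy the universal coefficient theorem \cite{RS87}. By property (T) there is a direct sum decomposition
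\[
C^*(G)=\C p\oplus I ,
\]
in which $p$ acts in each unitary representation as the projection onto the fixed vectors. The regular representation $\lambda\colon C^*(G)\to C^*_r(G)$ annihilates $p$.

\subsection{Non-tempered representations}

\begin{theorem}[\cite{Tad86,Tad92}]
\label{thm-tadic}
The map $\sigma\mapsto \Ind_P^G\sigma$ is a bijection from the non-tempered part of the unitary dual of $L$ to the nontrivial, non-tempered part of the unitary dual of $G$.
\end{theorem}

This is read from the references as follows. By \cite{Tad86}, the non-tempered irreducible unitary representations of $\mathrm{GL}(3,k)$, other than characters, are the representations $\mu\times\sigma$ induced from a unitary character $\mu$ of $k^\times$ and a non-tempered irreducible unitary representation $\sigma$ of $L$. The pair $(\mu,\sigma)$ is unique. So twisting by unitary characters acts freely on these representations, and each orbit has one member with $\mu=1$. By \cite{Tad92}, they restrict irreducibly to $G$, with different orbits giving inequivalent restrictions. Moreover every irreducible unitary representation of $G$ occurs in the restriction of one of $\mathrm{GL}(3,k)$, and the first is tempered if and only if the second is.

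Put $J=C(\PP)\rtimes G$. Since $\PP$ is compact, there is a canonical map $C^*(G)\to J$.

\begin{corollary}
\label{cor-injective}
The map $I\to J$ is injective.
\end{corollary}

\begin{proof}
Every representation induced from $P$ extends to $J$. These include the regular representation, and all the non-tempered irreducible representations of $I$.
\end{proof}

\begin{lemma}
\label{lem-k-theory}
The map $\lambda\colon I\to C^*_r(G)$ is an isomorphism in $K$-theory.
\end{lemma}

\begin{proof}
Let $N$ be its kernel, and let $N_L$ be the kernel of $C^*(L)\to C^*_r(L)$. We know that $K_*(N_L)=0$, so it is enough to show that $N$ is Morita equivalent to $N_L$.

By the imprimitivity theorem \cite{Rie74}, $J$ is Morita equivalent to $C^*(P)$. Let $J'$ be the quotient of $J$ that corresponds to $C^*(L)$, and let $N'\subseteq J'$ be the ideal that corresponds to $N_L$. The representation of $J'$ attached to $\sigma\in\widehat L$ pulls back to $\Ind_P^G\sigma$ on $C^*(G)$. Parabolic induction preserves temperedness, so $N$ is mapped into $N'$. By Theorem~\ref{thm-tadic}, pullback along $N\to N'$ is a bijection between the classes of irreducible representations. Hence this map is injective, and its image is a rich subalgebra of the liminal algebra $N'$. By \cite[Sec.\,11.1]{Dix77} it is surjective.
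\end{proof}

\subsection{Integration of cycles}

For the rest of the paper, $A$ and $B$ are separable $C^*$-algebras with trivial $G$-action. By integrating the representation of $G$ in a cycle we obtain a map
\[
\Int\colon KK^G(A,B)\longrightarrow KK\bigl(C^*(G)\otimes A,B\bigr).
\]
It is the composition of $j^G$ with the trivial representation of $G$, and therefore
\begin{equation}
\label{eq-int}
\Int(\gamma x)=\bigl(j^G(\gamma)\otimes 1_A\bigr)\otimes_{C^*(G)\otimes A}\Int(x).
\end{equation}

\begin{definition}
The \emph{invariant index} $\ind(x)\in KK(A,B)$ is the restriction of $\Int(x)$ to $\C p\otimes A$.
\end{definition}

\begin{lemma}
\label{lem-index}
$\ind(\gamma x)=0$ for every $x\in KK^G(A,B)$.
\end{lemma}

\begin{proof}
Write $\gamma=\beta\otimes_D\alpha$ with $D$ proper. The full and reduced crossed products of $D$ coincide, so
$[p]\otimes j^G(\beta)=[\lambda(p)]\otimes j_r^G(\beta)=0$.
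Thus $[p]\otimes j^G(\gamma)=0$, and \eqref{eq-int} applies.
\end{proof}

\begin{theorem}
\label{thm-int}
If $x\in KK^G(A,B)$ satisfies $\gamma x=0$ and $\ind(x)=0$, then $\Int(x)=0$.
\end{theorem}

\begin{proof}
Let $\Gamma\in KK(I,I)$ be obtained by composing $j^G(\gamma)$ with the inclusion of $I$ and the projection onto $I$. Since $\lambda$ annihilates $p$, we have $\Gamma\otimes[\lambda]=[\lambda]\otimes j^G_r(\gamma)$ in $KK(I,C^*_r(G))$. By Theorem~\ref{thm-lafforgue} and Lemma~\ref{lem-k-theory}, $\Gamma$ is the identity on $K_*(I)$. So it is invertible, by the universal coefficient theorem.

Let $y$ be the restriction of $\Int(x)$ to $I\otimes A$. The other component of $\Int(x)$ is $\ind(x)=0$, so \eqref{eq-int} gives $(\Gamma\otimes 1_A)\otimes y=0$. Hence $y=0$.
\end{proof}

\section{A symbol calculus}
\label{sec-symbols}

\subsection{Characters of congruence subgroups}

The trace pairing identifies the dual of $\mathfrak{sl}(3,k)$ with $\mathfrak{g}^*=M_3(k)/k$. The image $\Lambda\subseteq\mathfrak{g}^*$ of $M_3(\OO)$ is the lattice dual to $\mathfrak{sl}(3,\OO)$. Define a norm on $\mathfrak{g}^*$ by
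$|\xi|=\inf\{\,q^m : \xi\in\varpi^{-m}\Lambda\,\}$,
and fix a character $\psi$ of $k$ that is trivial on $\OO$ but not on $\varpi^{-1}\OO$. The map $u\mapsto u-1$, taken modulo $\varpi^m$, induces a group isomorphism
\begin{equation}
\label{eq-abelian}
K_n/K_m\cong \varpi^n\mathfrak{sl}(3,\OO)\big/\varpi^m\mathfrak{sl}(3,\OO)
\qquad (1\le n\le m\le 2n).
\end{equation}

\begin{definition}
Let $m\ge 1$ and $n=\lceil m/2\rceil$. A \emph{cell of level $m$} is a coset $c=\xi_c+\varpi^{-n}\Lambda$ with $|\xi_c|=q^m$. We fix such an element $\xi_c$ for each cell, and represent it by a matrix in $\varpi^{-m}M_3(\OO)$. We denote by $e_c\in C^*(K)\subseteq C^*(G)$ the projection associated to the character
\[
\psi_c(u)=\psi\bigl(\tr(\xi_c(u-1))\bigr)\qquad (u\in K_n).
\]
\end{definition}

There is one cell of level $1$, and its projection is the normalized characteristic function $e_{K_1}$. For $m\ge 2$, the cells of level $m$ correspond by \eqref{eq-abelian} to the characters of $K_n/K_m$ that are nontrivial on $K_{m-1}$. Their projections add up to $e_{K_m}-e_{K_{m-1}}$. So the $e_c$ are mutually orthogonal, and $\sum_c e_c=1$ in the strict topology.

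The next lemma is an instance of the intertwining argument used by Howe \cite{How77}.

\begin{lemma}
\label{lem-howe}
For each $g\in G$ there is a constant $C$ with the following property. If $c$ and $c'$ are cells, the larger of whose levels is $m$, and if $e_{c'}\,g\,e_c\ne 0$, then $|\xi_{c'}-g\xi_cg^{-1}|\le Cq^{m/2}$.
\end{lemma}

\begin{proof}
Choose $a\ge 0$ so that conjugation by $g$ and by $g^{-1}$ maps $M_3(\OO)$ into $\varpi^{-a}M_3(\OO)$, and put $n=\lceil m/2\rceil+a$. For $u\in K_n$,
\[
\psi_{c'}(u)\,e_{c'}\,g\,e_c=e_{c'}\,ug\,e_c=\psi_c(g^{-1}ug)\,e_{c'}\,g\,e_c .
\]
Hence the matrix $\eta=\xi_{c'}-g\xi_cg^{-1}$, which lies in $\varpi^{-2n}M_3(\OO)$, satisfies $\psi(\tr(\eta(u-1)))=1$ for all $u\in K_n$. By \eqref{eq-abelian}, applied to $K_n/K_{2n}$, its class in $\mathfrak{g}^*$ belongs to $\varpi^{-n}\Lambda$. So we may take $C=q^{a+1}$.
\end{proof}

\subsection{Quantization}

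Let $S=\PP(\mathfrak{g}^*)$ be the compact space of lines in $\mathfrak{g}^*$. Define a unital $*$-homomorphism from $C(S)$ to $\Mult(C^*(G))$ by the strictly convergent sum
\begin{equation}
\label{eq-op}
\Op(f)=\sum_c f([\xi_c])\,e_c .
\end{equation}

\begin{remark}
\label{rem-commute}
Each $e_c$ lies in $C^*(K)$. So any adjointable operator between unitary representations of $G$ on Hilbert modules that intertwines the actions of $K$ also intertwines the actions of $\Op(f)$.
\end{remark}

\begin{theorem}
\label{thm-op}
Let $f\in C(S)$.
\begin{enumerate}[\rm (i)]
\item $g\Op(f)g^{-1}-\Op(g\cdot f)\in C^*(G)$ for every $g\in G$.
\item The function $g\mapsto g\Op(f)g^{-1}$ is norm-continuous.
\item In $\Mult(J)$, the commutator of $\Op(f)$ with any $b\in C(\PP)$ belongs to $J$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $f$ and $b$ are locally constant. Put $f'=g\cdot f$ and $T=\Op(f')g-g\Op(f)$. Then
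\[
e_{c'}Te_c=\bigl(f'([\xi_{c'}])-f'([g\xi_cg^{-1}])\bigr)\,e_{c'}\,g\,e_c .
\]
In the notation of Lemma~\ref{lem-howe} and its proof, at least one of $\xi_{c'}$ and $g\xi_cg^{-1}$ has norm $q^{m-a}$ or more. If $e_{c'}ge_c\ne 0$, their difference has norm at most $Cq^{m/2}$. So when $m$ is large, $f'$ takes the same value on the two lines. Thus only finitely many of the elements $e_{c'}Te_c$ are nonzero, which proves (i).

There is an integer $s\ge 1$ such that, when $|\xi|=q^m$, the value $f([\xi])$ depends only on the coset $\xi+\varpi^{s-m}\Lambda$. For $m\ge 2s$ this coset is a union of cells, and the sum of their projections is the projection associated to a character of $K_{m-s}/K_m$. That projection lies in $C^*(K_{m-s})$, and it commutes with $K_s$, because $K_s$ preserves the coset. For large $m$ it also commutes with $b$, since $b$ is then $K_{m-s}$-invariant. So $\Op(f)$ is the sum of an element of $C^*(G)$ and a multiplier that commutes with $K_s$ and with $b$. This proves (ii) and (iii).
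\end{proof}

\subsection{Matrices of rank one}

Let $Z\subseteq S$ be the set of points that are represented by a matrix of rank one. Adding a nonzero scalar to such a matrix raises its rank. So a point $z\in Z$ has a well-defined image line $\ell(z)\in\PP$ and a well-defined kernel plane, and $Z$ is homeomorphic to the compact space of all pairs consisting of a line and a plane. Let $Z_0\subseteq Z$ be the closed subset on which the line lies in the plane.

\begin{lemma}
\label{lem-amenable}
The following $G$-spaces are amenable:
\[
S\setminus Z,\qquad Z_0,\qquad (S\times\PP)\setminus\{\,(z,\ell(z)) : z\in Z\,\}.
\]
\end{lemma}

\begin{proof}
It suffices to show that the stabilizers are solvable. If a nonscalar matrix $\xi\in M_3(k)$ is not cyclic, then its invariant factors have degrees $1$ and $2$, and so $\xi-a$ has rank one for some $a\in k$. Hence a point outside $Z$ is represented by a cyclic matrix $\xi$, whose centralizer is abelian. An element $g$ that fixes the point satisfies $g\xi g^{-1}=a\xi+b$ for unique $a\in k^\times$ and $b\in k$. So the quotient of the stabilizer by the centralizer embeds in the affine group of $k$, and the stabilizer is solvable.

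The stabilizer of a point of $Z_0$ preserves a flag. So does the stabilizer of $(z,l)\in Z\times \PP$ when $l\ne\ell(z)$, since it preserves two distinct lines.
\end{proof}

\begin{definition}
The \emph{symbol algebra} $\Sigma$ consists of those $f\in C(S)$ such that $f|_Z=r(f)\circ\ell$ for some function $r(f)\in C(\PP)$. We put
\[
\Psi=\bigl\{\,(T,f)\in\Mult(I)\oplus\Sigma \;:\; T-\Op(f)\in I\,\bigr\}.
\]
\end{definition}

From here on, $G$ acts on $I$ and on $J$ by conjugation. By Theorem~\ref{thm-op}, $\Psi$ is a unital $G$-algebra, and we have two extensions of $G$-algebras:
\begin{gather}
\label{eq-ext-sigma}
0\longrightarrow C_0(S\setminus Z)\longrightarrow\Sigma\stackrel{r}{\longrightarrow} C(\PP)\longrightarrow 0,\\
\label{eq-ext-psi}
0\longrightarrow I\longrightarrow\Psi\longrightarrow\Sigma\longrightarrow 0 .
\end{gather}

\section{Dilations of equivariant extensions}
\label{sec-dilations}

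We need to know that \eqref{eq-ext-sigma} and \eqref{eq-ext-psi} give exact sequences in $KK^G$. This section develops a general test, which combines a device of Baaj and Skandalis \cite[Sec.\,7]{BS89} with Arveson's method of quasicentral approximate units \cite{Arv77}. See \cite{Tho00,FGT21} for related work on equivariant extensions and liftings.

\subsection{Dilations and exact sequences}

Consider an extension of $G$-algebras
\begin{equation}
\label{eq-ext}
0\longrightarrow N\longrightarrow M\longrightarrow D\longrightarrow 0 ,
\end{equation}
and write $\bar m\in D$ for the image of $m\in M$.

\begin{definition}
A \emph{dilation} of \eqref{eq-ext} consists of a $G$-equivariant Hilbert $N$-module $E$, an equivariant $*$-homomorphism $\varphi\colon D\to\Adj(E)$, and a contraction $W\in\Adj(N,E)$, such that
\begin{enumerate}[\rm (i)]
\item $g\mapsto g(W)-W$ is a norm-continuous map into $\Cpt(N,E)$, and
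\item $W^*\varphi(\bar m)W-m\in N$ for all $m\in M$, where $m$ is viewed as a multiplier of $N$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{lem-exact}
If \eqref{eq-ext} has a dilation, then the sequence
\[
KK^G(D\otimes A,B)\longrightarrow KK^G(M\otimes A,B)\longrightarrow KK^G(N\otimes A,B)
\]
is exact.
\end{lemma}

\begin{proof}
Define $\widetilde W\colon L^2(G,N)\to L^2(G,E)$ by $(\widetilde Wv)(t)=t(W)v(t)$. This contraction is exactly equivariant for the actions $(gv)(t)=g(v(g^{-1}t))$. Write $\Cpt=\Cpt(L^2(G))$. By (i), the operator $(1\otimes T)(\widetilde W-W\otimes 1)$ is compact for each $T\in\Cpt$. So by (ii),
\[
\widetilde W^*\bigl(\varphi(\bar m)\otimes T\bigr)\widetilde W-m\otimes T\in N\otimes\Cpt .
\]
View $M\otimes\Cpt$ as a subalgebra of $\Mult(N\otimes\Cpt)\oplus(D\otimes\Cpt)$. The formula shows that
\[
z\longmapsto\bigl(\widetilde W^*(\varphi\otimes\mathrm{id})(z)\widetilde W,\;z\bigr)
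\]
maps $D\otimes\Cpt$ into $M\otimes\Cpt$. It is an equivariant, completely positive and contractive section, and it remains one after tensoring with $A$. Extensions with such a section give exact sequences \cite[Sec.\,7]{BS89}, and $KK^G$ is unchanged by tensoring with $\Cpt$.
\end{proof}

\subsection{A local criterion}
\label{sec-local}

Now let $M$ be a unital $G$-algebra and $N$ an invariant ideal with $M/N=C(X)$, where $X$ is a compact $G$-space. Let $D\subseteq C(X)$ be an invariant $C^*$-subalgebra, and let $M_D\subseteq M$ be its inverse image. For $x\in X$ we write $m(x)=\bar m(x)$, and if $v$ belongs to a Hilbert $M$-module we write $\|v\|_x=\langle v,v\rangle(x)^{1/2}$.

\begin{definition}
An open or closed invariant subset $Y\subseteq X$ is \emph{good} if the following holds. Given compact sets $Q\subseteq Y$ and $\Omega\subseteq G$, a finite set $\mathcal{F}\subseteq D$, and $\varepsilon>0$, there are an equivariant Hilbert $M$-module $E$, an equivariant $*$-homomorphism $\varphi\colon D\to\Adj(E)$, and a vector $v\in E$ with $\|v\|\le 1$, such that
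\begin{equation}
\label{eq-good}
\bigl|\langle v,\varphi(f)v\rangle(x)-f(x)\bigr|<\varepsilon
\quad\text{and}\quad \|gv-v\|_x<\varepsilon
\end{equation}
for all $x\in Q$, $g\in\Omega$ and $f\in\mathcal{F}$.
\end{definition}

\begin{remark}
\label{rem-normalize}
It is enough that $\|v\|_x\le 1$ for $x\in Y$. Indeed, multiplying $v$ by $\max(1,\langle v,v\rangle)^{-1/2}$ then makes $\|v\|\le 1$ without affecting \eqref{eq-good}.
\end{remark}

\begin{lemma}
\label{lem-good}
If $Y$ is amenable, then it is good.
\end{lemma}

\begin{proof}
Take $\zeta$ as in Definition~\ref{def-amenable}, and extend it to a continuous function on $X\times G$, supported in $X\times\Omega'$ for some compact set $\Omega'$. Choose a partition of unity $\rho_1,\dots,\rho_n$ on $X$ and points $x_1,\dots,x_n\in X$ so that
\[
\rho_i(y)\ne 0\quad\Rightarrow\quad |f(ty)-f(tx_i)|<\varepsilon
\qquad\forall t\in\Omega',\ \forall f\in\mathcal{F}.
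\]
Let $f\in D$ act on the $i$th summand of $\mathcal{H}=L^2(G)^n$ as multiplication by $t\mapsto f(tx_i)$. This is an equivariant representation $\varphi$. Define a continuous function $w\colon X\to\mathcal{H}$ by
\[
w(x)_i(t)=\zeta(x,t)\,\rho_i(t^{-1}x)^{1/2}.
\]
The second factor is invariant under $(x,t)\mapsto(gx,gt)$, and $\sum_i\rho_i=1$. Therefore $\|w(x)\|=\|\zeta_x\|$ and
\[
\|g\cdot w(g^{-1}x)-w(x)\|=\|g\cdot\zeta_{g^{-1}x}-\zeta_x\| .
\]
For $x\in Y$ and $f\in\mathcal F$, the number $\langle w(x),\varphi(f)w(x)\rangle$ is within $\varepsilon$ of $f(x)\|\zeta_x\|^2$. Let $E=\mathcal{H}\otimes M$, and let $v\in E$ be any lift of $w$. Then \eqref{eq-good} holds, with $\varepsilon$ multiplied by a constant that depends only on $\mathcal{F}$.
\end{proof}

\begin{lemma}
\label{lem-glue}
If a closed invariant set $X_0\subseteq X$ and its complement are both good, then $X$ is good.
\end{lemma}

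\begin{proof}
Fix $\Omega$, $\mathcal{F}$ and $\varepsilon$. We may assume that $\Omega$ is symmetric and contains the identity. Choose $(E_0,\varphi_0,v_0)$ so that \eqref{eq-good} holds on $X_0$. By compactness of $\Omega$, it holds on an open set $U\supseteq X_0$.

There is a function $h\in C_c(X\setminus X_0)$ with $0\le h\le 1$, such that $h=1$ outside $U$ and $\|g\cdot h-h\|\le\varepsilon^2$ for all $g\in\Omega$. To obtain it, average $n\ge\varepsilon^{-2}$ functions $h_i\in C_c(X\setminus X_0)$ with values in $[0,1]$, where $h_1=1$ outside $U$ and $h_{i+1}=1$ on $\Omega\cdot\operatorname{supp}(h_i)$.

Next choose $(E_1,\varphi_1,v_1)$ so that \eqref{eq-good} holds on the support of $h$. Lift $h$ to $b\in M$ with $0\le b\le 1$, and put
\[
\varphi=\varphi_0\oplus\varphi_1,\qquad v=v_0(1-b)^{1/2}\oplus v_1b^{1/2}\in E_0\oplus E_1 .
\]
Then $\|v\|\le 1$, and
\[
\langle v,\varphi(f)v\rangle(x)=(1-h(x))\langle v_0,\varphi_0(f)v_0\rangle(x)+h(x)\langle v_1,\varphi_1(f)v_1\rangle(x).
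\]
For $f\in\mathcal F$, each inner product that occurs with a nonzero coefficient is within $\varepsilon$ of $f(x)$. Likewise, for $g\in\Omega$,
\[
\|gv-v\|_x\le(1-h(x))^{1/2}\|gv_0-v_0\|_x+h(x)^{1/2}\|gv_1-v_1\|_x+2\|g\cdot h-h\|^{1/2},
\]
and this is less than $4\varepsilon$.
\end{proof}

\subsection{Construction of dilations}

The passage from approximate to exact dilations rests on the following partition of unity.

\begin{lemma}
\label{lem-partition}
Let $N$ be an invariant ideal in a $G$-algebra $M$. For $n\ge 1$, let $\Omega_n\subseteq G$ be compact, and let $\mathcal{M}_n\subseteq M$ and $\mathcal{N}_n\subseteq N$ be finite. There are positive elements $d_0,d_1,\ldots\in N$ with $\sum d_n^2=1$ strictly, such that for $n\ge 1$ the norms
\[
\|g(d_n)-d_n\|,\qquad \|[m,d_n]\|,\qquad \|bd_n\|
\qquad(g\in\Omega_n,\ m\in\mathcal{M}_n,\ b\in\mathcal{N}_n)
\]
are all at most $4^{-n}$.
\end{lemma}

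\begin{proof}
By \cite[Lemma\,1.4]{Kas88}, $N$ has an increasing approximate unit $\{u_n\}$ that is quasicentral in $M$ and asymptotically invariant, uniformly on compact subsets of $G$. Pass to a sufficiently sparse subsequence, and put $d_0=u_1^{1/2}$ and $d_n=(u_{n+1}-u_n)^{1/2}$.
\end{proof}

Fix, from now on, an increasing sequence of compact open sets $\Omega_n$ with union $G$.

\begin{theorem}
\label{thm-dilation}
In the setting of Section~\textup{\ref{sec-local}}, if $X$ is good, then the extension $0\to N\to M_D\to D\to 0$ has a dilation.
\end{theorem}

\begin{proof}
Choose increasing finite sets $\mathcal{M}_n\subseteq M_D$ with dense union. Choose $(E_n,\varphi_n,v_n)$ so that \eqref{eq-good} holds on all of $X$, for $\Omega_n$, for the image of $\mathcal{M}_n$, and for $\varepsilon=4^{-n}$. The elements
\begin{equation}
\label{eq-errors}
\langle gv_n-v_n,gv_n-v_n\rangle\quad\text{and}\quad
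\langle v_n,\varphi_n(\bar m)v_n\rangle-m
\qquad(g\in\Omega_n,\ m\in\mathcal{M}_n)
\end{equation}
form a compact subset of $M$, and each has distance less than $4^{-n}$ from $N$. So all of them are within $4^{-n}$ of some finite set $\mathcal{N}_n\subseteq N$. Apply Lemma~\ref{lem-partition}. Then $\|d_nzd_n\|\le 2\cdot 4^{-n}$ for every element $z$ in \eqref{eq-errors}.

Put $E=\bigoplus_{n\ge 1}E_nN$ and $\varphi=\bigoplus_{n\ge 1}\varphi_n$, and define $Wb=(v_nd_nb)_{n\ge 1}$. Since $\|v_n\|\le 1$ and $\sum d_n^2=1$ strictly, $W$ is an adjointable contraction. The $n$th component of $g(W)-W$ is the compact operator given by the vector
\[
(gv_n-v_n)d_n+gv_n\,(g(d_n)-d_n).
\]
It depends continuously on $g$, and its norm is at most $3\cdot 2^{-n}$ on $\Omega_n$. This gives condition (i). As for condition (ii),
\[
W^*\varphi(\bar m)W-m=\sum_{n\ge 1}d_n\bigl(\langle v_n,\varphi_n(\bar m)v_n\rangle-m\bigr)d_n+\sum_{n\ge 1}d_n[m,d_n]-d_0^2m .
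\]
If $m\in\bigcup\mathcal{M}_n$, then both series converge in norm, so the right-hand side lies in $N$. The general case follows by continuity.
\end{proof}

\section{The two symbol extensions}
\label{sec-two}

\subsection{The symbol algebra}

\begin{theorem}
\label{thm-sigma}
The extension \eqref{eq-ext-sigma} has a dilation.
\end{theorem}

\begin{proof}
In Section~\ref{sec-local} take $M=C(S)$, $X=Z$ and $D=\ell^*C(\PP)$, so that $M_D=\Sigma$. The closed set $Z_0$ is amenable, and hence good. By Lemma~\ref{lem-glue} and Theorem~\ref{thm-dilation}, it remains to show that $Z\setminus Z_0$ is good.

Let $\widetilde S\subseteq S\times\PP$ be the set of pairs $([\xi],l)$ for which $l$ is the eigenline of an algebraically simple eigenvalue of $\xi$. By the implicit function theorem, the projection $\widetilde S\to S$ is a local homeomorphism. Its fibers have at most three points. Summation over the fibers gives a $C(S)$-valued inner product on $C_c(\widetilde S)$, and the completion $E$ is an equivariant Hilbert module on which $C(\PP)$ acts by multiplication.

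A point $z\in Z\setminus Z_0$ is represented by a matrix with eigenvalues $t,0,0$, where $t\ne 0$. So the fiber over $z$ is the single point $(z,\ell(z))$. Given compact sets $Q\subseteq Z\setminus Z_0$ and $\Omega\subseteq G$, choose $v\in C_c(\widetilde S)$ with $0\le v\le 1$ that is equal to $1$ over $Q\cup\Omega^{-1}Q$. Both quantities in \eqref{eq-good} vanish on $Q$, and Remark~\ref{rem-normalize} completes the proof.
\end{proof}

\begin{corollary}
\label{cor-sigma}
The element $\gamma$ acts as the identity on $KK^G(\Sigma\otimes A,B)$.
\end{corollary}

\begin{proof}
This is true with $C(\PP)$ in place of $\Sigma$, by Lemma~\ref{lem-plane}. It is true with $C_0(S\setminus Z)$ in place of $\Sigma$, by Lemma~\ref{lem-amenable} and Theorem~\ref{thm-tu}. Now multiply the exact sequence of Lemma~\ref{lem-exact} by the idempotent $1-\gamma$.
\end{proof}

\subsection{Passage to the projective plane}

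To treat \eqref{eq-ext-psi} we shall first construct a dilation over $J=C(\PP)\rtimes G$, and then transfer it to $I$.

\begin{lemma}
\label{lem-over-j}
The extension of $\Sigma$ by $J$ that is defined by $\Op$ has a dilation.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm-op}, the formula $f\otimes b\mapsto\Op(f)b$ defines an equivariant $*$-homomorphism from $C(S\times\PP)$ to $\Mult(J)/J$, and the associated pullback $M\subseteq\Mult(J)\oplus C(S\times\PP)$ is a unital $G$-algebra. In Section~\ref{sec-local} take $X=S\times\PP$ and $D=\Sigma\otimes 1$, and let $X_0=\{(z,\ell(z)):z\in Z\}$.

The complement of $X_0$ is good by Lemmas~\ref{lem-amenable} and~\ref{lem-good}. For $X_0$ itself, take $E=M$ and $v=1$, and let $\varphi(f)$ be left multiplication by the element $(r(f),1\otimes r(f))\in M$. This is an equivariant $*$-homomorphism, the vector $v$ is invariant, and $1\otimes r(f)$ agrees with $f\otimes 1$ on $X_0$. So $X_0$ is good. Lemma~\ref{lem-glue} and Theorem~\ref{thm-dilation} now apply.
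\end{proof}

Fix a faithful, nondegenerate representation $\pi$ of $J$, of infinite multiplicity, on a separable Hilbert space $\mathcal{H}$. The Hilbert $I$-module $\mathcal{H}\otimes I$ is equivariant for the action $g(w\otimes a)=\pi(g)w\otimes ag^{-1}$, and $J$ acts equivariantly on it through $\pi$. For an operator $V\colon I\to\mathcal{H}\otimes I$ we have $g(V)=\pi(g)Vg^{-1}$. The transfer is made by the following equivariant version of Voiculescu's theorem; compare \cite{GS22}.

\begin{lemma}
\label{lem-voiculescu}
There is a $K$-invariant contraction $V\in\Adj(I,\mathcal{H}\otimes I)$ such that
\begin{enumerate}[\rm (i)]
\item $V^*V-1\in I$,
\item $g\mapsto g(V)-V$ is a norm-continuous map into the compact operators, and
\item $\pi(z)V$ is compact for every $z\in J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The algebra $I$ is separable, nuclear and nonunital, and by Corollary~\ref{cor-injective} it acts faithfully on $\mathcal{H}$. Kasparov's absorption theorem \cite[Thm.\,6]{Kas80}, applied to its unitalization, provides isometries $U_i\in\Adj(I,\mathcal{H}\otimes I)$ with $\|\pi(a)U_i-U_ia\|\to 0$ for all $a\in I$. If $d\in I$, then
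\[
(\pi(g)U_i-U_ig)\,d=\pi(g)\bigl(U_id-\pi(d)U_i\bigr)+\bigl(\pi(gd)U_i-U_igd\bigr).
\]
This tends to zero uniformly on each $\Omega_n$, because $\Omega_nd$ is norm-compact.

Take $d_n$ from Lemma~\ref{lem-partition}, with $M=N=I$. For each $n\ge 0$ choose $V_n$ from among the $U_i$, so that for $n\ge 1$ we have $\|(\pi(g)V_n-V_ng)d_n\|\le 4^{-n}$ on $\Omega_n$. Identifying $\pi$ with a countable direct sum of copies of itself, define an isometry $V'$ by $V'a=(V_nd_na)_{n\ge 0}$. The $n$th component of $g(V')-V'$ is
\[
(\pi(g)V_n-V_ng)\,d_ng^{-1}+V_n(g(d_n)-d_n).
\]
It is compact and continuous in $g$, and for $n\ge 1$ its norm is at most $2\cdot 4^{-n}$ on $\Omega_n$. So $V'$ satisfies (ii). The average $V=\int_Kg(V')\,dg$, for normalized Haar measure, is a compact perturbation of $V'$. It is a $K$-invariant contraction satisfying (i) and (ii).

Integrating (ii) shows that $\pi(a)V-Va$ is compact for every $a\in C^*(G)$. The operator $Va$ is compact, since $a$ acts on $I$ as an element of $I$. So $\pi(a)V$ is compact. The products $ba$, with $b\in C(\PP)$, span a dense subspace of $J$, and (iii) follows.
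\end{proof}

\begin{theorem}
\label{thm-psi}
The extension \eqref{eq-ext-psi} has a dilation.
\end{theorem}

\begin{proof}
Let $(E,\varphi,W)$ be the dilation given by Lemma~\ref{lem-over-j}. Identify $J\otimes_J(\mathcal{H}\otimes I)$ with $\mathcal{H}\otimes I$, and put
\[
E'=E\otimes_J(\mathcal{H}\otimes I),\qquad \varphi'=\varphi\otimes 1,\qquad W'=(W\otimes 1)V .
\]
Every $T\in\Cpt(J,E)$ is a limit of operators $Tz$ with $z\in J$, so $(T\otimes 1)V$ is compact by Lemma~\ref{lem-voiculescu}(iii). Therefore
\[
g(W')-W'=(g(W)\otimes 1)(g(V)-V)+\bigl((g(W)-W)\otimes 1\bigr)V
\]
is compact, and it is norm-continuous in $g$. For $f\in\Sigma$ we have, modulo $I$,
\[
W'^*\varphi'(f)W'=V^*\pi(W^*\varphi(f)W)V\equiv V^*\pi(\Op(f))V=V^*V\Op(f)\equiv\Op(f).
\]
The two congruences come from parts (iii) and (i) of Lemma~\ref{lem-voiculescu}. The equality between them comes from Remark~\ref{rem-commute}.
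\end{proof}

\section{The main results}
\label{sec-main}

\subsection{The complement of the gamma element}

We regard classes in $KK(A,B)$ as equivariant classes by letting $G$ act trivially.

\begin{theorem}
\label{thm-main}
Let $k$ be a non-archimedean local field, let $G=\mathrm{SL}(3,k)$, and let $A$ and $B$ be separable $C^*$-algebras with trivial $G$-action. The invariant index is an isomorphism
\[
\ind\colon (1-\gamma)KK^G_*(A,B)\stackrel{\cong}{\longrightarrow}KK_*(A,B),
\]
and its inverse is multiplication by $1-\gamma$.
\end{theorem}

\begin{proof}
Since $B$ may be replaced by its suspension, it suffices to work in degree zero. By Lemma~\ref{lem-index}, $\ind((1-\gamma)y)=y$ for all $y\in KK(A,B)$. So we need only show that if $\gamma x=0$ and $\ind(x)=0$, then $x=0$.

Represent $x$ by a cycle $(E,F)$ on which $A$ acts nondegenerately. For $a\in A$ and $b\in C^*(G)$, the operator $[F,b]a$ is compact. Taking $b=p$, we may split the cycle into its compressions to $pE$ and $(1-p)E$. The first has trivial $G$-action and represents $\ind(x)=0$. So we may assume that $pE=0$, and then $I$ acts nondegenerately on $E$. By averaging, we may also assume that $F$ commutes with $K$.

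The representation of $I$ on $E$ extends to $\Mult(I)$, and so gives an equivariant representation of $\Psi$ that commutes with $A$. By Remark~\ref{rem-commute}, $F$ commutes with every $\Op(f)$. Hence $(E,F)$ defines a class
\[
\widetilde x\in KK^G(\Psi\otimes A,B),
\]
whose pullback along the unit $\C\to\Psi$ is $x$.

We claim that $\widetilde x$ restricts to zero on $I\otimes A$. Let $I_0$ denote $I$ with the trivial action. If we replace the action of $G$ on $E$ by the trivial one, then $(E,F)$ defines a class $y\in KK^G(I_0\otimes A,B)$. This class is obtained from $\Int(x)$ by restriction, so $y=0$ by Theorem~\ref{thm-int}. Now $I\otimes A$, with $G$ acting by left multiplication, is an equivariant imprimitivity bimodule from $I\otimes A$ to $I_0\otimes A$. Its tensor product with the module underlying $y$ is $E$, with the \emph{original} action of $G$. On this tensor product $F$ is an $F$-connection, since $F$ commutes with $I\otimes A$ modulo compact operators. So the restriction of $\widetilde x$ is the Kasparov product of the bimodule with $y$, which proves the claim.

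By Theorem~\ref{thm-psi} and Lemma~\ref{lem-exact}, $\widetilde x$ is the pullback of a class in $KK^G(\Sigma\otimes A,B)$. Corollary~\ref{cor-sigma} gives $\gamma\widetilde x=\widetilde x$, and therefore $x=\gamma x=0$.
\end{proof}

\begin{corollary}
\label{cor-ring}
The invariant index and pullback to the building give isomorphisms
\[
R^0(G)\cong\Z\times RK^0_G(\Bld)\qquad\text{and}\qquad R^1(G)\cong RK^1_G(\Bld),
\]
of which the first is an isomorphism of rings.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm-main}, $(1-\gamma)R^0(G)$ is infinite cyclic, generated by the idempotent $1-\gamma$, while $(1-\gamma)R^1(G)=0$. Combine this with Theorem~\ref{thm-gamma}(iii) and Lemma~\ref{lem-index}.
\end{proof}

\subsection{A description by parahoric subgroups}

Fix a chamber of $\Bld$. It is a triangle, and it is a strict fundamental domain for $G$. The stabilizers $G_\tau$ of its faces are compact open subgroups. Their character rings form a complex
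\begin{equation}
\label{eq-complex}
\bigoplus_{\dim\tau=0}R(G_\tau)\longrightarrow\bigoplus_{\dim\tau=1}R(G_\tau)\longrightarrow\bigoplus_{\dim\tau=2}R(G_\tau),
\end{equation}
whose differentials are the alternating sums of the restriction maps. Denote its cohomology groups by $H^0$, $H^1$ and $H^2$.

\begin{theorem}
There are isomorphisms of abelian groups
\[
R^0(G)\cong\Z\oplus H^0\oplus H^2\qquad\text{and}\qquad R^1(G)\cong H^1 .
\]
Each of $H^0$, $H^1$ and $H^2$ is countable and has infinite rank.
\end{theorem}

\begin{proof}
Representable $K$-theory is an equivariant cohomology theory \cite{EM09}, and $RK^*_G(G/G_\tau)$ is $R(G_\tau)$, concentrated in even degree. So in the spectral sequence of the skeletal filtration of $\Bld$, the even rows of the first page are copies of \eqref{eq-complex}, and the odd rows vanish. Since $\Bld$ is two-dimensional, there are no higher differentials. Thus $RK^1_G(\Bld)\cong H^1$, and there is an exact sequence
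\[
0\longrightarrow H^2\longrightarrow RK^0_G(\Bld)\longrightarrow H^0\longrightarrow 0 .
\]
It splits, because $H^0$ is a subgroup of a free abelian group. The isomorphisms now follow from Corollary~\ref{cor-ring}, and countability is clear.

For the ranks, tensor \eqref{eq-complex} with $\C$. We obtain a complex of locally constant class functions. It is a complex of modules over the locally constant functions on the profinite space of integral characteristic polynomials. Taking the stalk at a polynomial is an exact operation, so it is enough to show that the cohomology has nonzero stalks, in all three degrees, at infinitely many polynomials.

Let $t\in K$ be diagonal, with distinct eigenvalues. The elements of $G$ with the same characteristic polynomial as $t$ form a single conjugacy class $G/T$, where $T$ is the diagonal torus. The $G_\tau$-conjugacy classes in its intersection with $G_\tau$ are relatively open. They correspond to the $T$-orbits of simplices in $G\cdot\tau$ that are fixed by $t$. So the stalk is the complex of $T$-invariant cochains on the fixed subcomplex $\Bld^t$, which is nonempty and convex.

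Write $T=T_0\times\Z^2$ with $T_0$ compact. Taking $T_0$-coinvariants is exact on smooth complex representations, so it turns the chain complex of $\Bld^t$ into a resolution of $\C$. The terms are free $\C[\Z^2]$-modules, because stabilizers are compact. The cohomology of the stalk is therefore $H^*(\Z^2,\C)$, which has dimensions $1$, $2$ and $1$.
\end{proof}

\end{document}
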